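\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{lem}[Theo]{Lemma}
\newtheorem{prop}[Theo]{Proposition}
\theoremstyle{remark}
\newtheorem{Rema}{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\bo}{\bar\omega}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\Gi}{\Gamma^{\rm in}}
\newcommand{\Go}{\Gamma^{\rm out}}
\newcommand{\bGi}{\bar\Gamma^{\rm in}}
\newcommand{\bGo}{\bar\Gamma^{\rm out}}
\newcommand{\jy}{\langle y\rangle}


\begin{document}
\title[Inviscid limit and loss of uniqueness]{On the inviscid limit and the loss of uniqueness for the Boussinesq system with zero viscosity}
\author{Claude}
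\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a temperature lying in $L^r$ for all $r<2$ for which the two-dimensional Boussinesq system with zero viscosity, started from rest, has a continuum of solutions. All of them are vanishing viscosity limits, with fixed data and no force. The exponent $2$ is sharp. We also prove that the inviscid limit of the unforced planar Navier--Stokes equations can fail to exist for a vorticity lying in $L^p$ for all finite $p$.
\end{abstract}
\maketitle

\section{Introduction}
We are concerned with the Boussinesq system in the plane,
$$(B_{\nu,\kappa})\left\lbrace
\begin{array}{l}
\partial_t v+v\cdot\nabla v-\nu\Delta v+\nabla \pi=\theta e_{2},\\
\partial_{t}\theta+v\cdot\nabla\theta-\kappa\Delta \theta=0,\\
\diver v=0,\\
v_{|t=0}=v^0,\quad \theta_{|t=0}=\theta^0.
\end{array}\right.$$
The unknowns are the velocity $v$, the pressure $\pi$ and the temperature $\theta$, and $e_2=(0,1)$. The conductivity $\kappa>0$ is fixed, while the viscosity $\nu\ge0$ is zero or tends to zero.

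For $\nu=0$, Chae \cite{Cha} proved that smooth solutions are global. Hmidi and Keraani \cite{HK} found that the temperature needs no smoothness at all: there is a unique global solution when $v^0\in B^{1+2/p}_{p,1}$ and $\theta^0\in L^r$, with $2<r\le p<\infty$. Danchin and Paicu \cite{DP} then treated bounded vorticities, in the spirit of Yudovich's theorem \cite{Y}.

Two questions remain. Is the restriction $r>2$ due to the method? And if uniqueness fails for rougher temperatures, does the limit $\nu\to0$ pick out one solution? We answer both in the negative.

\begin{Theo}\label{thm1}
Let $\kappa>0$. There is a compactly supported function $\theta^0$, smooth away from the origin and belonging to $L^r(\RR^2)$ for all $1\le r<2$, with the following property. The system $(B_{0,\kappa})$ with data $(0,\theta^0)$ has a family $(v_\alpha,\theta_\alpha)_{\alpha\in[0,2\pi[}$ of pairwise distinct global weak solutions such that
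$$
v_\alpha\in L^\infty_{\rm loc}(\RR_+;L^2\cap W^{1,p}),\quad 4\le p<\infty,\qquad
\theta_\alpha\in L^\infty(\RR_+;L^r),\quad 1<r<2 .
$$
Each of them is the limit, along a sequence $\nu\to0$, of the unique solutions of $(B_{\nu,\kappa})$ with the same data $(0,\theta^0)$. The velocities converge locally uniformly and the temperatures converge weakly.
\end{Theo}

The argument also applies when the temperature vanishes and the singularity is placed in the initial velocity.

\begin{Theo}\label{thm2}
There is a divergence-free field $v^0\in L^2(\RR^2)$, whose vorticity is compactly supported and belongs to $L^p$ for all $1\le p<\infty$, with the following property. As $\nu\to0$, the solutions of the unforced Navier--Stokes equations with datum $v^0$ have a continuum of limit points for the locally uniform convergence. These are global weak solutions of the Euler equations with vorticity in $L^\infty(\RR_+;L^p)$ for all $1\le p<\infty$.
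\end{Theo}

\begin{Rema}
Both ranges of exponents are optimal, except that we do not treat the case $r=2$. If $v^0=0$ and $\theta^0\in L^r$ is compactly supported, with $r>2$, the solution of \cite{HK} satisfies $\nabla v,\nabla\theta\in L^1_{\rm loc}(\RR_+;L^\infty)$. The usual $L^2$ estimate of the difference then shows that the viscous solutions converge to it. For bounded vorticity the inviscid limit of the Navier--Stokes equations exists, see \cite{Ch}.
\end{Rema}

Let us describe the closest results. Vishik \cite{V} used an unstable radial vortex to prove non-uniqueness for the Euler equations with $L^p$ vorticity and a force, see also \cite{CFMS}. Albritton, Colombo and Mescolini \cite{ACM} studied the inviscid limit in that forced setting, with data perturbed according to $\nu$. For the unforced Euler equations, Coiculescu recently obtained distinct renormalized solutions from nested vortex rings, along which an instability travels outward. We know this work, and related ones by Choi and by Hou, Qin, Song and Zhang, through the account given in the introduction of \cite{ABC}. We borrow from it the idea of nested rings; the picture of an error climbing through infinitely many scales in finite time goes back to Lorenz \cite{Lo}. For a passive scalar with a prescribed velocity, the lack of selection by vanishing diffusion is proved in \cite{CCS}. To our knowledge, the non-uniqueness from rest for $(B_{0,\kappa})$ is new, and so is the divergence of the inviscid limit for fixed data and no force.

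The main step of the proof is Theorem \ref{transfer}. While it diffuses, the temperature creates a sequence of concentric unstable vortices, up to a remainder that we can only bound. At a suitable viscosity $\nu_N$, the vortices smaller than the $N$-th one are damped, and the $N$-th one is destabilized by a tiny perturbation contained in the data. Its quadrupole moment destabilizes the next larger vortex, and so on up to the largest one. We do not compute the final orientation of the largest vortex. We show instead that it turns once when the perturbation turns once. Hence it can be prescribed, and this can be done independently for infinitely many values of $N$.

Section 2 contains the notation and the facts needed about a single vortex. The transfer of the instability is studied in Section 3. Theorems \ref{thm1} and \ref{thm2} are proved in Sections 4 and 5. The construction of the vortex and a commutator estimate are postponed to two appendices.

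\section{Notation and preliminaries}
A point $y\in\RR^2$ is identified with $z=re^{i\varphi}$, and $\jy=(1+|y|^2)^{1/2}$. The words even and odd refer to the symmetry $y\mapsto-y$. All our vorticities are even and all our velocities are odd. The radial component of a vector field $U$ is denoted by $U_r$.

Let $K=\nabla^\perp\Delta^{-1}$ be the Biot--Savart operator. We have $(K\omega)_r=0$ when $\omega$ is radial, and
\begin{equation}\label{BS1}
\|K\omega\|_{L^\infty}\le C\|\omega\|_{L^1}^{1/3}\|\omega\|_{L^4}^{2/3}.
\end{equation}
On even functions the kernel $k(y-y')$ of $K$ may be replaced by $\frac12(k(y-y')+k(y+y'))$, which is $O(|y|/|y'|^2)$ for $|y'|\ge2|y|$. Therefore, for every $R>0$,
\begin{equation}\label{BS2}
|K\omega(y)|\le C|y|\log\Big(e+\frac R{|y|}\Big)\Big(\|\omega\|_{L^\infty}+\int\frac{|\omega(y')|}{R^2+|y'|^2}dy'\Big).
\end{equation}
The quadrupole moment of $\omega$ is $q[\omega]=\int\bar z^2\omega\,dy$. Suppose that $\omega$ is even and supported in $|y'|\le r_0/2$. Expanding $\log|z-z'|$ gives, for $|y|\ge r_0$,
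\begin{equation}\label{multi}
(K\omega)_r(y)=-\re\Big(\frac{q[\omega]}{2\pi i}\,r^{-3}e^{2i\varphi}\Big)+O\Big(\int|y'|^3|\omega(y')|dy'\Big).
\end{equation}

We use two spaces of even real distributions: $X\subset H^{-2}(\RR^2)$ with the $H^{-2}$ norm, and $Y$ with the norm $\|d\|_Y=\|\jy^6d\|_{L^\infty}$. Given a radial $\bo\in C_c^\infty$, we set $\bar v=K\bo$ and
$$
Ld=-\bar v\cdot\nabla d-Kd\cdot\nabla\bo,\qquad \Psi=\frac1{2\pi i}\,r^{-3}\bo'(r)e^{2i\varphi}.
$$
The next two propositions are proved in Appendix A.

\begin{prop}\label{vortex}
There exist a radial $\bo\in C_c^\infty$ with zero mean, supported in an annulus $\{2r_0\le|y|\le2\}$ with $r_0>0$, a smooth function $\Phi=\Phi_0(r)e^{2i\varphi}$ supported in the same annulus, a number $\lambda\in\CC$ with $\gamma:=\re\lambda>0$, and a bounded $\RR$-linear map $\Pi:X\to\CC$ with the following properties. We write $d^\perp=d-\re((\Pi d)\Phi)$.
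\begin{itemize}
\item[1)] We have $L\Phi=\lambda\Phi$, $\Pi\re(a\Phi)=a$ for $a\in\CC$, and, for $\tau\ge0$,
$$\Pi e^{\tau L}=e^{\lambda\tau}\Pi,\qquad \|e^{\tau L}d^\perp\|_X\le Ce^{\gamma\tau/2}\|d\|_X.$$
\item[2)] There are $c_1,c_2\neq0$ such that $q[\re(a\Phi)]=c_1a$ and $\Pi\re(a\Psi)=c_2a$.
\end{itemize}
\end{prop}

\begin{prop}\label{orbit}
There is an even solution $W\in L^\infty_{\rm loc}(\RR;H^4)$ of $\partial_\tau W+KW\cdot\nabla W=0$, bounded in $L^1\cap L^\infty$ and supported in $|y|\le C(1+\max(\tau,0))$, such that
$$
\|W(\tau)-\bo-\re(e^{\lambda\tau}\Phi)\|_{H^4}\le Ce^{2\gamma\tau},\qquad\tau\le0 .
$$
\end{prop}

For $a\in\CC\setminus\{0\}$ we define $\tau_a=\gamma^{-1}\log(1/|a|)$, $e^{i\phi_a}=ae^{\lambda\tau_a}$ and
$$W_a(\tau,r,\varphi)=W(\tau-\tau_a,r,\varphi+\phi_a/2).$$
This is again a solution of the Euler equations. For $\tau\le\tau_a$ it equals $\bo+\re(ae^{\lambda\tau}\Phi)+O(|a|^2e^{2\gamma\tau})$, and for all $\tau$
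\begin{equation}\label{qa}
q[W_a(\tau)]=ae^{\lambda\tau_a}\,q[W(\tau-\tau_a)].
\end{equation}

We also need a linear estimate that tolerates viscosity and rough drifts. As in \cite{BGS}, the semigroup is used in a weak norm and the transport structure in a strong one.

\begin{lem}\label{linear}
Let $U$ be a bounded, odd, divergence-free field, let $\epsilon>0$, and let $d\in C([0,T];Y)$ solve
\begin{equation}\label{E}
\partial_\tau d+U\cdot\nabla d-\epsilon\Delta d+Kd\cdot\nabla B=f .
\end{equation}
Set $d^*(\tau)=\sup_{s\le\tau}\|d(s)\|_Y$ and
$$
\ee(\tau)=\epsilon+\sup_y\jy^{-2}\big(|U-\bar v|+|U\cdot y|\big)+\|\jy^6\nabla(B-\bo)\|_{L^\infty}.
$$
Then
\begin{align}
\label{L1}&\Big|\frac d{d\tau}\Pi d-\lambda\Pi d-\Pi f\Big|\le C\ee\|d\|_Y,\\
\label{L2}&\|d^\perp(\tau)\|_Y\le Ce^{\gamma\tau/2}\|d(0)\|_Y+C\int_0^\tau e^{\gamma(\tau-s)/2}\big(\|f\|_Y+\ee\|d\|_Y\big)ds .
\end{align}
If moreover $\|f\|_Y\le g+\varsigma d^*$ and $\int_0^T(\ee+\varsigma)d\tau\le M$, then
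\begin{equation}\label{L3}
d^*(\tau)\le C_Me^{\gamma\tau}\Big(\|d(0)\|_Y+\int_0^\tau e^{-\gamma s}g(s)ds\Big).
\end{equation}
\end{lem}
\begin{proof}
We have $\partial_\tau d=Ld+f+f'$, with
$$f'=-\diver((U-\bar v)d)+\epsilon\Delta d-Kd\cdot\nabla(B-\bo),\qquad\|f'\|_X\le C\ee\|d\|_Y .$$
Proposition \ref{vortex} gives \eqref{L1}, and also \eqref{L2} with $\|d^\perp\|_X$ on the left-hand side. Since $\Phi\in C_c^\infty$, subtracting the equation of $\re((\Pi d)\Phi)$ from \eqref{E} yields
$$
\partial_\tau d^\perp+U\cdot\nabla d^\perp-\epsilon\Delta d^\perp=-Kd^\perp\cdot\nabla\bo+f'',\qquad\|f''\|_Y\le C(\|f\|_Y+\ee\|d\|_Y).
$$
If a bounded sequence of $Y$ tends to zero in $X$, its image under $K$ tends to zero locally uniformly. Hence
$$\|Kd^\perp\cdot\nabla\bo\|_Y\le\tfrac\gamma4\|d^\perp\|_Y+C\|d^\perp\|_X.$$
Moreover $|(U\cdot\nabla-\epsilon\Delta)\jy^{-6}|\le C\ee\jy^{-6}$. The maximum principle thus gives
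$$
\frac d{d\tau}\|d^\perp\|_Y\le\frac\gamma4\|d^\perp\|_Y+C\|d^\perp\|_X+C(\|f\|_Y+\ee\|d\|_Y),
$$
and \eqref{L2} follows by integration. Finally, \eqref{L3} follows from \eqref{L1}, \eqref{L2} and Gronwall's lemma applied to $\sup_{s\le\tau}e^{-\gamma s}\|d(s)\|_Y$.
\end{proof}

\section{Transfer of the instability}
Let $\mu\ge500$, let $\rho\in[1,2]$, and let $n_0$ be an integer. For $m\ge n_0$ we set
$$
\ell_m=\frac1{m!},\qquad\Omega_m=\rho\mu^m,\qquad\omega_m=\bo+\re(s_m\Phi),\qquad|s_m|\le m^{-9/2}.
$$
The complex numbers $s_m$ will be called the seeds. We fix $N>2n_0$ and assume that
\begin{equation}\label{seeds}
\nu=\nu_N:=\mu^{N+1}\ell_{N+1}^2,\qquad|s_N|=N^{-9/2},\qquad s_m=0\ \hbox{ if } m>N/2,\ m\ne N .
\end{equation}
Let $v$ be a bounded, continuous, odd, divergence-free field on $[0,1]\times\RR^2$, and let $\Gamma_m$ solve
\begin{equation}\label{Gm}
\partial_t\Gamma_m+v\cdot\nabla\Gamma_m=\nu\Delta\Gamma_m,\qquad\Gamma_m(0,x)=\Omega_m\omega_m(x/\ell_m).
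\end{equation}
We say that $v$ is {\it admissible} with constant $C_0$ if
\begin{equation}\label{adm}
v=\sum_{m\ge n_0}K\Gamma_m+b,\qquad|b(t,x)|\le C_0t^{-1/4}|x|\log(e+1/|x|).
\end{equation}
Let $\chi\in C_c^\infty(\RR^2)$ be radial and equal to $1$ for $|x|\le2$. The orientation of the largest vortex is measured by
$$
J(v)=\int(x_1-ix_2)^2\chi(x/\ell_{n_0})\curl v(t_*,x)\,dx,\qquad t_*=\frac{3.9\log n_0}{\gamma\,\Omega_{n_0}} .
$$

\begin{Theo}\label{transfer}
One can fix $\mu$ so that the following holds. For every $C_0$ and every large enough $n_0$ there is $j_0>0$, independent of $N$, $\rho$ and the seeds, such that every admissible field satisfies $|J(v)|\ge j_0$. Moreover, suppose that $s_N$ describes the circle $|s_N|=N^{-9/2}$, the other parameters being fixed, and that $v$ is an admissible field depending continuously in $L^\infty$ on $s_N$. Then $J(v)$ winds once around the origin.
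\end{Theo}

\begin{proof}
{\it Choice of the constants.} By Propositions \ref{vortex} and \ref{orbit}, $q[W(s)]$ equals $c_1e^{\lambda s}+O(e^{2\gamma s})$ for $s\le0$, and is $O(1+s^2)$ for $s\ge0$. So
$$\widehat q(\xi)=\int_\RR e^{-\xi s}q[W(s)]\,ds$$
is holomorphic in the strip $0<\re\xi<\gamma$. It does not vanish identically, by injectivity of the Fourier transform. We fix $\mu$ such that
\begin{equation}\label{mu}
\mu\ge\max(500,\,120\,C_1/\gamma),\qquad\widehat q(\lambda/\mu)\ne0,
\end{equation}
where $C_1$ appears in Step 1 and depends only on $\bo$. A large constant $S$ will be fixed in Step 3, and $n_0$ is chosen last. The constants $C$ may depend on $\mu$ and $C_0$, but not on $n$, $n_0$, $N$, $\rho$ or the seeds. They depend on $S$ only where indicated. The notation $O(n^{-\infty})$ means $O(n^{-k})$ for every $k$, with the same uniformity.

\medskip
{\it Rescaling.} Let $n_0\le n\le N$. The {\it units of level $n$} are $y=x/\ell_n$ and $\tau=\Omega_nt$; vorticities are divided by $\Omega_n$ and velocities by $\Omega_n\ell_n$. We only consider times $\tau\le6\gamma^{-1}\log n$.

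In these units, $v$, $\Gamma_n$, $\sum_{m>n}\Gamma_m$ and $\sum_{m<n}\Gamma_m$ are denoted by $U$, $w_n$, $\Gi$ and $\Go$, and we keep the letter $b$. The viscosity becomes $\epsilon\le\mu n^{-2}$. The Lebesgue norms of $\Gamma_m$ do not increase, so \eqref{BS1} and \eqref{adm} give
\begin{equation}\label{crude}
\|Kw_n\|_{L^\infty}\le C,\qquad\|K\Gi\|_{L^\infty}\le\frac Cn,\qquad|b|\le\beta\jy,\quad\beta(\tau):=2^{-n}\tau^{-1/4}.
\end{equation}
Let $B=e^{\epsilon\tau\Delta}\bo$, $\bGi$ and $\bGo$ be the radial functions obtained from $w_n$, $\Gi$ and $\Go$ by deleting the drift and the seeds in \eqref{Gm}. Thus
$$\bGo=\sum_{m<n}\mu^{m-n}B_m(y/l_m),\qquad l_m=\ell_m/\ell_n\ge n,\qquad B_m=e^{\epsilon\tau l_m^{-2}\Delta}\bo .$$
The functions $B-\bo$ and $B_m-\bo$ are $O(n^{-2}\log n)$ in the Schwartz class. Their gradients are $O(n^{-\infty})$ for $|y|\le r_0$. We set
$$
d=w_n-B,\qquad D=\Go-\bGo,\qquad F=U-Kw_n,\qquad G(\tau)=\sup_{|y|\ge r_0}|(K\Gi)_r| .
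$$
Radial vorticities create no radial velocity, hence
\begin{equation}\label{Ur}
U_r=(Kd+KD+K\Gi+b)_r .
\end{equation}
Finally we define
$$\tau_*=3.9\,\gamma^{-1}\log n,\qquad a_n=e^{-\lambda\tau_*}\Pi d(\tau_*).$$
We shall prove, by induction from $n=N$ down to $n=n_0$, that
\begin{equation}\tag{$P_n$}
n^{-5}\le|a_n|\le n^{-4},\qquad\sup_{0\le\tau\le\tau_{a_n}+S}\|w_n(\tau)-W_{a_n}(\tau)\|_Y\le n^{-1/20}.
\end{equation}

\medskip
{\it Step 1: the larger vortices.} We use the norm
$$\|D\|_*=\|D\|_{L^\infty}+\int\frac{|D|}{n^2+|y|^2}\,dy .$$
The function $D$ solves $\partial_\tau D+U\cdot\nabla D-\epsilon\Delta D=-U\cdot\nabla\bGo$. If a field $V$ satisfies $|V_r|\le|y|+n$, a change of variables gives
$$
\|V\cdot\nabla\bGo\|_*\le\sum_{m<n}\mu^{m-n}\Big(\|(1+|y|)\nabla B_m\|_{L^\infty}+2\int\frac{|\nabla B_m|}{|y|}dy\Big).
$$
By \eqref{BS2} with $R=n$, it follows that $\|KD\cdot\nabla\bGo\|_*\le C_1\mu^{-1}\|D\|_*$, where $C_1$ depends only on $\bo$. From \eqref{crude} and \eqref{Ur} we also have
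$$\frac{|U\cdot y|}{n^2+|y|^2}\le C(n^{-1}+\|D\|_*+\beta).$$
Thus, as long as $\|D\|_*\le n^{-1/2}$, the maximum principle and the weighted $L^1$ estimate yield
\begin{align*}
\frac d{d\tau}\|D\|_*&\le\Big(\frac{C_1}\mu+Cn^{-1/2}+C\beta\Big)\|D\|_*\\
&\quad+\frac Cn\big(\|Kd\|_{L^\infty}+G\big)+C\beta+O(n^{-\infty}).
\end{align*}
By \eqref{mu}, $e^{C_1\tau/\mu}\le n^{1/20}$. Gronwall's lemma gives
\begin{equation}\label{out}
\log n\,\|D(\tau)\|_*\le n^{0.1}\|D(0)\|_*+n^{-0.9}\sup_{s\le\tau}\big(\|Kd\|_{L^\infty}+G\big)+O(n^{-\infty}).
\end{equation}
Here $\|D(0)\|_*\le C\sum_{m<n}\mu^{m-n}|s_m|\le Cn^{-4.5}$. When $n=N$, \eqref{seeds} even gives $\|D(0)\|_*=O(n^{-\infty})$.

The right-hand side of \eqref{out} is at most $Cn^{-0.9}$. So the assumption $\|D\|_*\le n^{-1/2}$ never fails, and \eqref{out} holds on the whole time interval. Since $\bo$ vanishes near the origin, we have $|K\bGo|\le Cn^{-1}\jy^2$. Together with \eqref{BS2} and \eqref{crude}, this gives, for $\tau\le 6\gamma^{-1}\log n$,
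\begin{equation}\label{F}
|F|+|F\cdot y|\le C(n^{-0.9}+\beta)\jy^2 .
\end{equation}

In Steps 2 and 3 we work on the largest interval $[0,T]\subset[0,\tau_*]$ on which $\|d\|_Y\le n^{-1/20}$. The function $d$ solves \eqref{E} with $f=-F\cdot\nabla B$. We have
\begin{equation}\label{ef}
\begin{aligned}
\ee&\le C(\|d\|_Y+n^{-0.9}+\beta),\\
\|f\|_Y&\le C(G+\log n\,\|D\|_*+\beta)+O(n^{-\infty}).
\end{aligned}
\end{equation}
By \eqref{BS2} we also have
\begin{equation}\label{eta}
|Kd+KD+b|\le\eta\,(|y|+n^{-1}),\qquad\eta:=C\log n\,(\|d\|_Y+\|D\|_*)+Cn\beta .
\end{equation}
In particular $\int_0^T(\ee+\eta)d\tau\le1$.

\medskip
{\it Step 2: linear growth when $n=N$.} The smaller vortices are damped by the viscosity. To see this, we pass for a moment to the units $(s,y')$ of level $N+1$, in which the viscosity is $1/\rho$. As $\bo$ is even with zero mean,
$$|\nabla e^{t\Delta}\bo(y)|\le C(1+t)^{-5/2}e^{-c|y|^2/(1+t)}.$$
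Since $\sum_{m>N}\mu^{m-N-1}(\ell_m/\ell_{N+1})^{1/2}\le2$, we deduce that
$$
\|\langle y'\rangle^k\nabla\bGi(s)\|_{L^1\cap L^4}\le Cs^{-1/2}(1+s)^{-1+k/2},\qquad k=0,1 .
$$
The function $D'=\Gi-\bGi$ vanishes initially. It solves a transport-diffusion equation with source $-(KD'+V)\cdot\nabla\bGi$, where $|V|\le C\eta\langle y'\rangle$ by \eqref{eta}. Therefore, by \eqref{BS1},
$$
\frac d{ds}\|D'\|_{L^1\cap L^4}\le\frac{C\|D'\|_{L^1\cap L^4}}{s^{1/2}(1+s)}+\frac{C\eta}{s^{1/2}(1+s)^{1/2}} .
$$
We apply Gronwall's lemma and return to the units of level $n=N$. This multiplies velocities by $\mu/(n+1)$, so
$$
G(\tau)\le Cn^{-1}\log^2n\,\sup_{s\le\tau}(\|d\|_Y+\|D\|_*)+O(n^{-\infty}).
$$
Combined with \eqref{out} and \eqref{ef}, this gives $\|f\|_Y\le Cn^{-0.9}d^*+C\beta+O(n^{-\infty})$. Now \eqref{L3} yields $d^*\le Cn^{-4.5}e^{\gamma\tau}\le Cn^{-0.6}$. Hence $T=\tau_*$, and \eqref{L1} and \eqref{L2} give
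\begin{equation}\label{top}
|a_N-s_N|\le CN^{-5.1},\qquad\|d^\perp(\tau_*)\|_Y\le CN^{-1.2}.
\end{equation}

\medskip
{\it Step 3: linear growth when $n<N$.} We first localize the smaller vortices. For $m>n$ let $I_k^m$ be the integral of $(1+n^2|y|^2)^{k/2}|\Gamma_m|$, in the units of level $n$. From \eqref{crude}, \eqref{Ur}, \eqref{eta} and $\epsilon n^2\le\mu$ we get
$$\frac d{d\tau}I_k^m\le C_k(I_{k-1}^m+\eta I_k^m),\qquad k\ge1,$$
while $I_0^m$ does not increase. Consequently
\begin{equation}\label{mom}
I_k^m(\tau)\le C_k(1+\tau-s)^kI_k^m(s),\qquad0\le s\le\tau\le T .
\end{equation}
Since $I_k^m(0)\le C_k\mu^{m-n}(\ell_m/\ell_n)^2$, we obtain
\begin{equation}\label{mom2}
\int|y|^k|\Gi|\,dy\le C_kn^{-2-k}\log^kn,\qquad|q[\Gi]-Q|\le Cn^{-6}\log^2n,
\end{equation}
where
$$Q(\tau)=\mu(n+1)^{-4}q[w_{n+1}(\mu\tau)]$$
is the contribution of level $n+1$.

The part of $\Gi$ lying in $|y|\ge r_0/2$ is $O(n^{-\infty})$ in $L^1$ and bounded in $L^4$. Its velocity is therefore $O(n^{-\infty})$, by \eqref{BS1}. We apply \eqref{multi} to the other part. This shows that $G+|Q|\le Cn^{-4}\log^2n$ and, together with \eqref{out}, that
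$$
f=\re(Q\Psi)+f_1,\qquad\|f_1\|_Y\le C(n^{-4.4}+n^{-0.9}d^*+\beta).
$$
From \eqref{L3} we infer
$$d^*\le Cn^{-4}\log^2n\;e^{\gamma\tau}\le Cn^{-0.1}\log^2n.$$
Hence $T=\tau_*$ again. Using \eqref{ef} in \eqref{L1} and \eqref{L2}, we find
\begin{equation}\label{an}
\Big|a_n-c_2\int_0^{\tau_*}e^{-\lambda\tau}Q(\tau)\,d\tau\Big|\le n^{-4.09},\qquad\|d^\perp(\tau_*)\|_Y\le n^{-0.19}.
\end{equation}

We now use $(P_{n+1})$. Set $\sigma=\tau_{a_{n+1}}$. Then $4\log(n+1)\le\gamma\sigma\le5\log(n+1)$, and so
\begin{equation}\label{sig}
cn^{-0.01}\le e^{-\gamma\sigma/\mu}\le n^{-4/\mu}.
\end{equation}
The integral in \eqref{an} equals
$$
(n+1)^{-4}e^{-\lambda\sigma/\mu}\int_{-\sigma}^{\mu\tau_*-\sigma}e^{-\lambda s/\mu}q[w_{n+1}(\sigma+s)]\,ds .
$$
For $-\sigma\le s\le S$, $(P_{n+1})$ and \eqref{qa} allow us to replace $q[w_{n+1}(\sigma+s)]$ by $a_{n+1}e^{\lambda\sigma}q[W(s)]$. By \eqref{sig}, this changes the last integral by $O(n^{-0.04})$.

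For $s\ge S$, both quantities are bounded by $C(1+s)^2$, with $C$ independent of $S$. For the first one this is \eqref{mom} with $k=2$, started at the time $\sigma/\mu$, where $\|w_{n+1}(\sigma)\|_Y\le\|W(0)\|_Y+1$. We fix $S$ so large that the two corresponding integrals over $s\ge S$ add up to at most $|\widehat q(\lambda/\mu)|/4$ in absolute value.

Lastly, the contribution of $s\le-\sigma$ to $\widehat q(\lambda/\mu)$ is $O(n^{-3})$. Collecting these estimates, we conclude that
\begin{equation}\label{rec}
a_n=c_2\,\widehat q(\lambda/\mu)\,(n+1)^{-4}e^{\lambda(1-1/\mu)\sigma}a_{n+1}\,(1+\varepsilon_n),\qquad|\varepsilon_n|\le\tfrac12 .
\end{equation}
As $|a_{n+1}e^{\lambda\sigma}|=1$, \eqref{sig} gives $cn^{-4.01}\le|a_n|\le n^{-4}$.

\medskip
{\it Step 4: the nonlinear phase.} Set $A=|a_n|e^{\gamma\tau_*}$. In both cases, $n=N$ and $n<N$, we have proved the first part of $(P_n)$, together with
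$$\tfrac12n^{-0.6}\le A\le n^{-0.1},\qquad\|d^\perp(\tau_*)\|_Y\le n^{-0.07}A .$$
Let $\tilde d=w_n-W_{a_n}$. By the previous steps and Proposition \ref{orbit},
$$
\sup_{\tau\le\tau_*}\|\tilde d(\tau)\|_Y\le Cn^{-0.1}\log^2n,\qquad\|\tilde d(\tau_*)\|_Y\le Cn^{-0.07}A .
$$
On $[\tau_*,\tau_{a_n}+S]$ the function $\tilde d$ solves \eqref{E} with $W_{a_n}$ in place of $B$ and with $f=-F\cdot\nabla W_{a_n}+\epsilon\Delta W_{a_n}$. According to \eqref{F},
$$
\|f\|_Y\le C_Sn^{-0.9},\qquad\ee\le C_S\big(e^{\gamma(\tau-\tau_{a_n})}+\|\tilde d\|_Y+n^{-0.9}\big).
$$
As long as $\|\tilde d\|_Y\le n^{-1/20}$, the integral of $\ee$ is at most $C_S$. Since $e^{\gamma(\tau_{a_n}-\tau_*)}=1/A$, estimate \eqref{L3} gives
$$
\|\tilde d(\tau)\|_Y\le C_Se^{\gamma(\tau-\tau_*)}(n^{-0.07}A+n^{-0.9})\le C_Sn^{-0.07}.
$$
For large $n_0$ this is smaller than $n^{-1/20}$. By continuity, $(P_n)$ holds.

\medskip
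{\it Step 5: conclusion.} Take $n=n_0$, so that $\Go=0$. By \eqref{crude}, \eqref{mom2} and \eqref{an},
$$
J(v)=\Omega_n\ell_n^4\,c_1e^{\lambda\tau_*}a_n\big(1+O(n^{-0.07})\big).
$$
This gives the lower bound on $|J(v)|$.

If $v$ depends continuously on $s_N$, so does each $\Gamma_m(t)$ in $L^2$, by the energy estimate for \eqref{Gm}. Thus all the $a_n$ are continuous and nonvanishing functions of $s_N$. By \eqref{top}, $a_N$ winds once around the origin. In \eqref{rec}, $\sigma$ is a continuous real function of $s_N$, so $a_n$ and $a_{n+1}$ have the same winding number. Hence $a_{n_0}$, and therefore $J(v)$, winds once.
\end{proof}

\section{Proof of Theorem \ref{thm1}}
The change of variables $(v,\theta)(t,x)=\sqrt\kappa\,(\tilde v,\tilde\theta)(t,x/\sqrt\kappa)$ reduces the problem to $\kappa=1$.

\subsection{A priori estimates}
Let $\omega=\curl v$ and $\mathcal R=\partial_1\Delta^{-1}$. Following an idea of Hmidi, Keraani and Rousset \cite{HKR}, we remove the buoyancy from the vorticity equation by setting $\Gamma=\omega-(1-\nu)^{-1}\mathcal R\theta$. A direct computation gives
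\begin{equation}\label{Gamma}
\partial_t\Gamma+v\cdot\nabla\Gamma-\nu\Delta\Gamma=\frac1{1-\nu}[\mathcal R,v\cdot\nabla]\theta .
\end{equation}

\begin{prop}\label{apriori}
Let $0<\nu\le\frac12$, $v^0=0$, and $\theta^0\in L^r$ for all $1\le r<2$. Then $(B_{\nu,1})$ has a unique solution in $C(\RR_+;(L^2\cap W^{1,8})\times L^{12/7})$. It depends continuously on $\theta^0$ for the $L^{12/7}$ norm, and $\|\theta(t)\|_{L^r}\le\|\theta^0\|_{L^r}$. For $t\le T$ and $4\le p<\infty$,
$$
\|v(t)\|_{L^2\cap W^{1,p}}\le C,\qquad\|\mathcal R\theta(t)\|_{L^8\cap L^\infty}+\|[\mathcal R,v\cdot\nabla]\theta(t)\|_{L^8\cap L^\infty}\le Ct^{-1/4},
$$
where $C$ depends only on $T$, $p$ and the $L^r$ norms of $\theta^0$.
\end{prop}
\begin{proof}
Local existence, uniqueness and continuous dependence follow from the contraction principle applied to the Duhamel formulation. Indeed $L^2\cap W^{1,8}\hookrightarrow L^\infty$, and $\nabla e^{t\Delta}$ maps $L^{12/7}$ into $L^8$ with norm $Ct^{-23/24}$, which is integrable near $t=0$. Global existence will follow from the bounds.

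Since $\diver v=0$, the Lebesgue norms of $\theta$ do not increase, and Nash's estimate
$$\|\theta(t)\|_{L^{r'}}\le Ct^{\frac1{r'}-\frac1r}\|\theta^0\|_{L^r},\qquad 1\le r\le r'\le\infty,$$
holds with a constant independent of $v$, see \cite{CL}. In particular $\|\theta(t)\|_{L^{3/2}\cap L^3}\le Ct^{-1/4}$. The energy estimate then bounds $\|v\|_{L^2}$.

The kernel of $\mathcal R$ is $O(|x|^{-1})$. Hence $\|\mathcal R\theta\|_{L^\infty}\le Ct^{-1/4}$, and $\|\mathcal R\theta\|_{L^p}\le C$ by the Hardy--Littlewood--Sobolev inequality. From \eqref{Gamma} and Proposition \ref{comm} we get
$$
\|\omega(t)\|_{L^p}\le C+C\int_0^ts^{-1/4}\|\omega(s)\|_{L^8}\,ds .
$$
Gronwall's lemma bounds $\|\omega\|_{L^8}$, and then $\|\omega\|_{L^p}$. The bound on the commutator follows from Proposition \ref{comm}.
\end{proof}

\subsection{The initial temperature}
Let $\mu$ be given by Theorem \ref{transfer}. Let $\chi_1\in C_c^\infty(\RR)$ be even and equal to $1$ on $[-1,1]$. For any sequence of seeds with $|s_m|\le m^{-9/2}$ we define
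\begin{gather*}
H_m(y)=\frac12\int_\RR\operatorname{sign}(y_1-s)\,\omega_m(s,y_2)\,ds,\\
\psi_m(x)=\mu^m\ell_m\,\chi_1\Big(\frac{x_1}{(2\mu)^m\ell_m}\Big)H_m\Big(\frac x{\ell_m}\Big),\qquad
\theta^0=-\sum_{m\ge n_0}\Delta\psi_m .
\end{gather*}
The functions $\psi_m$ are smooth and odd, and their supports shrink to the origin. Moreover
\begin{equation}\label{size}
\|\Delta\psi_m\|_{L^r}\le C\mu^m(2\mu)^{m/r}(m!)^{1-2/r},
\end{equation}
which is summable for every $r<2$. So $\theta^0$ has the properties required in Theorem \ref{thm1}, and its $L^r$ norms are bounded independently of $n_0$ and of the seeds. By uniqueness, the solution given by Proposition \ref{apriori} is odd.

Let us check \eqref{adm}, with $\rho=(1-\nu)^{-1}$. Since $\partial_1H_m=\omega_m$,
$$
\Gamma(0)=\rho\sum_m\partial_1\psi_m=\sum_m\Omega_m\omega_m(x/\ell_m)+E^0 .
$$
Here $E^0$ collects the terms in which the derivative falls on $\chi_1$. The $m$-th of them is bounded by $C2^{-m}$, and they are all supported in a fixed ball.

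By \eqref{Gamma}, \eqref{Gm} and Proposition \ref{apriori}, the function $E=\Gamma-\sum_m\Gamma_m$ is bounded in $L^8\cap L^\infty$ on $[0,1]$. Thus $b=v-\sum_mK\Gamma_m$ is an odd divergence-free field such that $\nabla b\in L^8$ and
$$\|\curl b(t)\|_{L^8\cap L^\infty}=\|E+\rho\mathcal R\theta\|_{L^8\cap L^\infty}\le Ct^{-1/4}.$$
Now \eqref{BS2} with $R=1$ gives \eqref{adm}, with a constant $C_0$ independent of $n_0$, $\nu$ and the seeds. We fix $n_0$ and $j_0$ according to Theorem \ref{transfer}.

\subsection{Choice of the seeds}
We choose by induction integers $N_1<N_2<\cdots$ and seeds $s_{N_k}$. All the other seeds are zero. We start with $N_1>2n_0$ such that $\nu_{N_1}\le\frac12$.

Suppose that $N_1,\dots,N_k$ and $s_{N_1},\dots,s_{N_{k-1}}$ have been chosen. Take $\nu=\nu_{N_k}$, and set for the moment $s_m=0$ for $m>N_k$. Then \eqref{seeds} holds with $N=N_k$. By Proposition \ref{apriori} the velocity depends continuously on $s_{N_k}$. Theorem \ref{transfer} therefore provides a value of $s_{N_k}$ for which
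$$J(v)=J_k,\qquad J_k=|J_k|e^{ik},\qquad|J_k|\ge j_0 .$$
By \eqref{size}, seeds of large index have an arbitrarily small effect on $\theta^0$ in $L^{12/7}$. We use once more the continuous dependence at the fixed viscosity $\nu_{N_k}$. It allows us to take $N_{k+1}\ge2N_k$ so large that no choice of the seeds of index at least $N_{k+1}$ changes this value of $J$ by more than $2^{-k}$.

This defines $\theta^0$. The solutions $(v^\nu,\theta^\nu)$ with data $(0,\theta^0)$ satisfy
\begin{equation}\label{Jk}
|J(v^{\nu_{N_k}})-J_k|\le2^{-k},\qquad k\ge1 .
\end{equation}

\subsection{Passage to the limit}
On each interval $[0,T]$, Proposition \ref{apriori} bounds $v^\nu$ in $L^\infty(W^{1,8})$. The equation then bounds $\partial_tv^\nu$ in $L^\infty(W^{-1,8}+L^{12/7})$. By Ascoli's theorem, every sequence $\nu\to0$ has a subsequence along which $v^\nu$ converges locally uniformly on $\RR_+\times\RR^2$. We may also assume that $\theta^\nu$ converges weakly-$*$ in $L^\infty(\RR_+;L^r)$ for $1<r<2$. This is enough to pass to the limit in $v^\nu\otimes v^\nu$ and $v^\nu\theta^\nu$. The limit is a global weak solution of $(B_{0,1})$ with data $(0,\theta^0)$, and it has the stated regularity.

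Given $\alpha\in[0,2\pi[$, choose integers $k\to\infty$ such that $e^{ik}\to e^{i\alpha}$. Let $(v_\alpha,\theta_\alpha)$ be a limit along a subsequence of the corresponding $\nu_{N_k}$. The time $t_*$ tends to $\bar t=3.9\,\gamma^{-1}\mu^{-n_0}\log n_0$. After an integration by parts in the definition of $J$, we can pass to the limit in \eqref{Jk}. We find that
$$
\int(x_1-ix_2)^2\chi(x/\ell_{n_0})\curl v_\alpha(\bar t,x)\,dx
$$
is a nonzero complex number with argument $\alpha$. The fields $v_\alpha$ are therefore pairwise distinct, and Theorem \ref{thm1} is proved. \qed

\section{Proof of Theorem \ref{thm2}}
We take $\rho=1$ and
$$
\omega^0(x)=\sum_{m\ge n_0}\mu^m\omega_m(x/\ell_m),\qquad v^0=K\omega^0 .
$$
The $m$-th term has $L^p$ norm at most $C\mu^m\ell_m^{2/p}$. It has zero mean, so its velocity has $L^2$ norm at most $C\mu^m\ell_m^2$. Hence the series defining $v^0$ converges in $L^2\cap W^{1,8}$, uniformly with respect to the seeds, and $\omega^0\in L^p$ for all finite $p$.

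For $\nu>0$ the Navier--Stokes equations have a unique global solution in $C(\RR_+;L^2\cap W^{1,8})$, which depends continuously on $v^0$. Its energy and the $L^p$ norms of its vorticity do not increase. Its vorticity is exactly $\sum_m\Gamma_m$, so \eqref{adm} holds with $b=0$. We choose the seeds and pass to the limit as in the last two subsections. This gives limit points $v_\alpha$, $\alpha\in[0,2\pi[$, which solve the Euler equations and are distinguished by the same integral. \qed

\appendix
\section{The unstable vortex}
\subsection*{Proof of Proposition \ref{vortex}}
We start from a piecewise constant shielded vortex of the kind studied by Flierl \cite{Fl}. We make a small hole at its center and smooth its edges; a similar smoothing is used in \cite{CFMS}.

Let $\vartheta\in C_c^\infty(]-1,1[)$ be even and nonnegative, with integral one. For small $h>0$ we define $\bo$ by $\bo(0)=0$ and
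\begin{gather*}
\bo'(r)=\sum_{j=1}^3\frac{\delta_j}{h^2}\,\vartheta\Big(\frac{r-R_j}{h^2}\Big),\\
(\delta_1,\delta_2,\delta_3)=\big(1,-\tfrac32,\tfrac12\big),\qquad(R_1,R_2,R_3)=\big(h,1,\sqrt{3-2h^2}\big).
\end{gather*}
Since $\sum\delta_j=\sum\delta_jR_j^2=0$, the function $\bo$ is supported in an annulus and has zero mean. Let $\zeta(r)=r^{-2}\int_0^rs\bo(s)ds$ be its angular velocity. On the three intervals $|r-R_j|\le h^2$ it equals respectively $0$, $\frac12$ and $0$, up to $O(h)$.

The flow of $\bar v$ is $(r,\varphi)\mapsto(r,\varphi+\tau\zeta(r))$. So $-\bar v\cdot\nabla$ generates on every Sobolev space a group with polynomial growth. With the symmetrized kernel, $K$ maps $X$ into $H^{-1}_{\rm loc}$, hence $d\mapsto Kd\cdot\nabla\bo$ is compact on $X$.

The essential growth bound of $e^{\tau L}$ is therefore at most $0$, see \cite[IV.2.12 and V.3.1]{EN}. This means that, for each $w>0$, the spectrum of $L$ in $\{\re\xi\ge w\}$ consists of finitely many eigenvalues of finite multiplicity, and that $e^{\tau L}=O(e^{w\tau})$ on the complementary spectral subspace.

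For $\re\xi>0$, the operator $(\xi+\bar v\cdot\nabla)^{-1}$ preserves Sobolev regularity and commutes with multiplication by radial functions. So every generalized eigenfunction with $\re\xi>0$ is the product of $\bo'$ and a smooth function. By rotation invariance, it suffices to consider
$$d=r^{-1}\bo'(r)u(r)e^{im\varphi},\qquad m\ \hbox{even}.$$
The operator $L$ vanishes for $m=0$, and negative values of $m$ are obtained by conjugation. For $m\ge2$, the operator $L$ acts on $u$ as $-i\mathcal A_m$, where
$$
\mathcal A_mu(r)=m\zeta(r)u(r)+\frac12\int k_m(r,s)\bo'(s)u(s)ds,\qquad k_m(r,s)=\Big(\frac{\min(r,s)}{\max(r,s)}\Big)^m .
$$
We regard $\mathcal A_m$ as an operator on $L^2(|\bo'|dr)$. The growth rates are the imaginary parts of its eigenvalues.

Only pairs $(r,s)$ at which $\bo'$ has opposite signs contribute to $\im\langle\mathcal A_mu,u\rangle$. Hence, for all $m\ge4$ and $\|u\|=1$,
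$$
|\im\langle\mathcal A_mu,u\rangle|\le\frac12\Big(\iint_{\bo'(r)>0>\bo'(s)}k_4^2\,|\bo'(r)\bo'(s)|\,dr\,ds\Big)^{1/2}.
$$
As $h\to0$, the right-hand side tends to $\frac12\cdot\frac19\cdot\sqrt{\frac34}=\frac1{12\sqrt3}$.

Now let $m=2$. After rescaling the three intervals, $\mathcal A_2$ acts on the fixed space $\bigoplus_jL^2(|\delta_j|\vartheta\,ds)$, and it converges in norm as $h\to0$. On functions with zero mean on each interval, the limit is a multiplication by real constants. On triples of constants it is given by the matrix
$$
\begin{pmatrix}\frac12&0&0\\[2pt]0&\frac14&\frac1{12}\\[2pt]0&-\frac14&\frac14\end{pmatrix},
$$
whose eigenvalues are $\frac12$ and $\frac14\pm\frac i{4\sqrt3}$.

We fix $h$ small. Then $\mathcal A_2$ has an algebraically simple eigenvalue $i\lambda$, with $\gamma=\re\lambda$ close to $\frac1{4\sqrt3}$. All the eigenvalues of $L$ other than $\lambda$ and $\bar\lambda$ have real part less than $\gamma/2$. Let $u$ be the eigenfunction and $\Phi=r^{-1}\bo'u\,e^{2i\varphi}$. The spectral projection on $\{\lambda,\bar\lambda\}$ has the form $d\mapsto\re((\Pi d)\Phi)$, and 1) follows.

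We tur to 2). We have $c_1=\pi\int r^2\bo'u\,dr$. The operator $\mathcal A_2$ is symmetric for the nondegenerate bilinear form $\int u_1u_2\bo'dr$. Since $i\lambda$ is simple, $\int u^2\bo'dr\neq0$, and
$$c_2=\frac1{2\pi i}\,\frac{\int r^{-2}\bo'u\,dr}{\int u^2\bo'\,dr}.$$
Consider $p(r)=\int k_2(r,s)\bo'(s)u(s)ds$. On the support of $\bo'$ we have $p=-2(2\zeta-i\lambda)u$. So $p$ is a nontrivial solution of the linear equation
$$p''+\frac{p'}r-\frac{4p}{r^2}=\frac{2\bo'}{r(2\zeta-i\lambda)}\,p,$$
whose coefficients are smooth for $r>0$. It cannot vanish on an interval. But $p(r)=r^2\int s^{-2}\bo'u\,ds$ for small $r$, and $p(r)=r^{-2}\int s^2\bo'u\,ds$ for large $r$. Thus $c_1c_2\ne0$. \qed

\subsection*{Proof of Proposition \ref{orbit}}
We use Grenier's method \cite{Gr}. We look for an approximate solution
$$
W^M=\bo+\re(e^{\lambda\tau}\Phi)+\sum_{2\le j+l\le M}e^{(j\lambda+l\bar\lambda)\tau}\Phi_{jl}.
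$$
Identifying the exponentials leads to equations $(j\lambda+l\bar\lambda-L)\Phi_{jl}=G_{jl}$, where $G_{jl}$ is a quadratic expression in the previous coefficients. They can be solved since $\re(j\lambda+l\bar\lambda)\ge2\gamma$. By the properties of $(\xi+\bar v\cdot\nabla)^{-1}$ noted above, the $\Phi_{jl}$ are even, smooth and supported in the annulus of Proposition \ref{vortex}. So $W^M$ solves the Euler equations up to an error $O(e^{(M+1)\gamma\tau})$ in $H^4$.

Let $W^M+R$ be the exact solution with $R(T)=0$, where $T$ is very negative. As long as $\|W^M-\bo\|_{H^5}\le1$ and $\|R\|_{H^4}\le1$, the usual energy estimate gives
$$
\frac d{d\tau}\|R\|_{H^4}\le C\|R\|_{H^4}+C_Me^{(M+1)\gamma\tau},
$$
with $C$ independent of $M$. Here we use that, for even $R$, the field $KR$ is controlled on bounded sets by $\|R\|_{H^4}$.

Choose $M\ge2$ with $M\gamma>C$. Then $\|R(\tau)\|_{H^4}\le C'_Me^{(M+1)\gamma\tau}$ on $[T,T_0]$, for some $T_0$ independent of $T$. The radial velocity is $O(e^{\gamma\tau})$ on bounded sets, so the supports remain in a fixed ball. Letting $T\to-\infty$ along a subsequence, we obtain $W$ on $]-\infty,T_0]$.

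This solution extends to all times, by the global regularity of the planar Euler equations. Its $L^1\cap L^\infty$ norm is conserved. So its velocity is bounded, and its support grows at most linearly. \qed

\section{Commutator estimate}
\begin{prop}\label{comm}
Let $v\in W^{1,8}$ be divergence-free, with vorticity $\omega$. Then, for $4\le p\le\infty$,
$$\|[\mathcal R,v\cdot\nabla]\theta\|_{L^p}\le C\|\omega\|_{L^8}\|\theta\|_{L^{3/2}\cap L^3}.$$
\end{prop}
\begin{proof}
Since $\diver v=0$, the commutator equals $\sum_j[\mathcal R\partial_j,v_j]\theta$. Each $\mathcal R\partial_j$ is a multiple of the identity plus a singular integral with kernel $O(|x|^{-2})$. Morrey's inequality gives $|v(x)-v(x')|\le C\|\omega\|_{L^8}|x-x'|^{3/4}$. Hence
$$|[\mathcal R,v\cdot\nabla]\theta|\le C\|\omega\|_{L^8}\;|x|^{-5/4}*|\theta| .$$
The kernel belongs to $L^{3/2}$ near the origin and to $L^3$ at infinity, which settles the case $p=\infty$. By the Hardy--Littlewood--Sobolev inequality, the convolution maps $L^{8/5}$ into $L^4$. The other cases follow by interpolation.
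\end{proof}

\end{document}
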